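\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\swapnumbers
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\V}{\mathbb V}
\newcommand{\mE}{\mathcal E}
\newcommand{\mH}{\mathcal H}
\newcommand{\mL}{\mathcal L}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mP}{\mathcal P}
\newcommand{\mS}{\mathcal S}
\newcommand{\mT}{\mathcal T}
\newcommand{\mZ}{\mathcal Z}
\newcommand{\D}{\langle D\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rep}{\operatorname{Re}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Op}{\operatorname{Op}}

\begin{document}

\title{Nonlinear stability of slowly rotating black holes in Einstein--scalar--Gauss--Bonnet gravity with positive cosmological constant}
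\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider Einstein--scalar--Gauss--Bonnet gravity with a positive cosmological constant, a massive scalar field and an arbitrary coupling function. For small coupling constant we construct a family of slowly rotating black holes, in general with scalar hair, and prove that it is nonlinearly asymptotically stable. No symmetry is imposed on the perturbations, convergence is exponential, and the estimates are uniform in the limit of general relativity. The equations are fully nonlinear, and their principal symbol is not scalar even on the background: the photon sphere splits into several trapped sets, which merge as the coupling tends to zero. The main step is a spectral gap that is uniform under this splitting. It is combined with para-differential energy estimates based on a symbolic symmetrizer.
\end{abstract}

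\section{Introduction and main result}

We prove the nonlinear stability of black holes in a theory of gravity in which different polarizations travel at different speeds. The unknown is a pair $\Phi=(g,\phi)$, consisting of a metric of signature $(-+++)$ and a scalar field, and the action is
\begin{equation}\label{action}
\int\Big(R-2\Lambda-|d\phi|^2-2\mathcal W(\phi)+\alpha\big(f(\phi)\,\mathcal G+f_1(\phi)|d\phi|^4\big)\Big)\,d\mathrm{vol}_g .
\end{equation}
Here $\mathcal G=|\mathrm{Riem}|^2-4|\mathrm{Ric}|^2+R^2$ is the Gauss--Bonnet scalar, $\alpha\in\R$, and $f,f_1,\mathcal W$ are smooth functions. Up to field redefinitions, \eqref{action} is the general parity-invariant scalar-tensor action with at most four derivatives \cite{We}. The case $f_1=0$ is Einstein--scalar--Gauss--Bonnet gravity. We assume
\begin{equation}\label{ass}
\Lambda>0,\qquad \mathcal W(0)=\mathcal W'(0)=0,\qquad \mathcal W''(0)>0 .
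\end{equation}
The Euler--Lagrange equations
\begin{equation}\label{EL}
E_\alpha(\Phi)=(E^{\mu\nu},E_\phi)=0
\end{equation}
are of second order. Initial data on $\{t=0\}$ consist of the induced metric and $\phi$, measured in $H^{N+1}$, and of the second fundamental form and the normal derivative of $\phi$, measured in $H^N$. They are subject to the constraints $E^{0\nu}=0$.

Let $g_b$, $b=(m,a)\in\R\times\R^3$, be the Kerr--de Sitter family in coordinates regular across the future horizons \cite[Section 3]{HV}. Fix $b_0=(m_0,0)$ with $m_0>0$ and $9\Lambda m_0^2<1$. Let $X$ be a compact spherical shell that extends slightly beyond the event horizon and the cosmological horizon of $g_{b_0}$. Our result is as follows.

\begin{theo}\label{main}
Assume \eqref{ass}.
\begin{enumerate}
\item[(i)] For $(\alpha,b)$ near $(0,b_0)$ there are smooth, stationary, axisymmetric solutions $\Phi_{\alpha,b}$ of \eqref{EL} on $\R\times X$. They depend smoothly on $(\alpha,b)$, the family is equivariant under rotations, and $\Phi_{0,b}=(g_b,0)$. If $\alpha f'(0)\ne0$, the scalar field is not constant.
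\item[(ii)] For every $s\in\mathbb N$ there are $N\in\mathbb N$ and $\delta,c,C>0$ with the following property. Let $|\alpha|+|b-b_0|<\delta$, and consider smooth initial data on $X$ that satisfy the constraints and have distance $\eps<\delta$ in $H^{N+1}\times H^N$ from those of $\Phi_{\alpha,b}$. Then \eqref{EL} has a smooth solution $\Phi$ on $[0,\infty)\times X$ with these data, and for some $b_\infty$ with $|b_\infty-b|\le C\eps^{1/2}$,
\begin{equation}\label{decay}
\|\Phi(t)-\Phi_{\alpha,b_\infty}\|_{H^{s+1}(X)}+\|\partial_t\Phi(t)\|_{H^s(X)}\le C\eps^{1/4}e^{-ct},\qquad t\ge0 .
\end{equation}
\end{enumerate}
\end{theo}

For the Einstein vacuum equations, the statement corresponding to (ii) is the theorem of Hintz and Vasy \cite{HV}. It was reproved by Fang \cite{Fa}, extended to charged black holes in \cite{H18}, and extended to the full subextremal range, conditionally on mode stability, in \cite{HPV}. For $\Lambda=0$ see the recent work of Hintz \cite{H26} and Szeftel \cite{Sz} and the references there. In all these results every wave propagates along the light cone of $g$.

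Much less is known for $\alpha\neq0$. Harmonic gauge is in general not strongly hyperbolic \cite{PR}, and local well-posedness at weak coupling was obtained by Kov\'acs and Reall \cite{KR} in a modified harmonic gauge. Hairy black holes and their stability have been studied by formal expansions and numerically, mostly for $\Lambda=0$; see \cite{Ka,ER,BSYG} and the survey \cite{BKKK}. To our knowledge, Theorem \ref{main} is the first nonlinear stability theorem for black holes in a theory whose higher-curvature terms change the characteristics. It does not cover massless fields, rapid rotation or large coupling.

The main obstacle is trapping. The estimates of Wunsch and Zworski \cite{WZ}, Nonnenmacher and Zworski \cite{NZ} and Dyatlov \cite{Dy} concern operators with scalar principal symbol. If $f'(0)\neq0$, the three physical polarizations have speeds that differ by amounts of order $\alpha$, and each has its own trapped set. They decouple only at frequencies much larger than $1/|\alpha|$. Indeed, the formal computation in \cite{BSYG} shows that the limits of high frequency and of small coupling do not commute. We treat all frequencies at once. As in \cite{Dy}, we commute with an operator whose symbol defines the unstable manifold. Here this symbol is a matrix with one eigenvalue for each polarization. The errors that couple different polarizations vanish at $\alpha=0$, and can therefore be divided by the differences of the speeds.

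We also use the gauge of \cite{KR}, the red-shift effect \cite{DR} together with Vasy's absorbing extension to a closed manifold \cite{Va}, and Hintz's pseudo-differential inner products \cite{H17}. The symmetrizer is quantized as in Sroczinski's global existence proof for dissipative hyperbolic systems \cite{Sr}. From \cite{HV} we take the mode stability of Schwarzschild--de Sitter and the idea of removing growing modes by gauge sources.

Section 2 provides a symmetrizer that is smooth up to $\alpha=0$, and the resulting energy estimates. Section 3 establishes the spectral gap and identifies the non-decaying modes. Section 4 proves part (ii) of Theorem \ref{main}. Part (i), which is used in Sections 3 and 4, is proved in Section 5 from the results of Section 2 alone.

\section{Results on the gauge-fixed equations}

\subsection{Notation, background and gauge}

Put $c_0=((27m_0^2)^{-1}-\Lambda/3)^{1/2}$ and
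$$x=\frac1{c_0}\Big(\frac1{3m_0}-\frac1r\Big),\qquad V(x)=x(1-2m_0c_0x)^{1/2}.$$
Then $1-2m_0/r-\Lambda r^2/3=c_0^2r^2(1-V^2)$. If $t_S$ is the static time and $t=c_0t_S-\int V(1-V^2)^{-1}dx$, the Schwarzschild--de Sitter metric becomes
\begin{equation}\label{g0}
g_0=g_{b_0}=r^2\big(-dt^2+(dx-V\,dt)^2+d\omega^2\big).
\end{equation}
We have $V'>0$. The horizons are at $V=\pm1$ and the photon sphere is at $x=0$. Set $\Phi_0=(g_0,0)$ and $n=\partial_t+V\partial_x$.

Write $X=[x_-,x_+]\times\mathbb S^2$. The lateral boundary $\R\times\partial X$ is spacelike, and causal curves can only leave through it. Fix two short closed intervals at the ends of $[x_-,x_+]$ on which $|V|>1$, and call them the \emph{collars}. Choose $\nu_0\in(0,1]$ with
\begin{equation}\label{nu}
V'\ge\nu_0\ \text{ on }X,\qquad |V|-1\ge\nu_0|x|\ \text{ on the collars},
\end{equation}
and set $\gamma_0=\nu_0/20$. An \emph{outflow cut-off} is a function $\psi\in C_c^\infty((x_-,x_+),[0,1])$ with $\psi=1$ outside the collars and $x\psi'\le0$.

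We embed $X$ in $\Sigma=\mathbb S^1\times\mathbb S^2$ and extend $V$ and $r>0$, hence $g_0$ and $n$. Other functions are extended from $X$ to $\Sigma$ by a fixed Seeley operator in $x$. Let $\chi(x)\ge0$ be smooth and vanish exactly on $X$. Tensors are identified with their components in the frame $dt$, $\omega_i\,dx+d\omega_i$ $(i=1,2,3)$, on which rotations act by constant matrices. Thus $\Phi$ takes values in an $11$-dimensional space $\V$.

Let $\Delta=\partial_x^2+\Delta_{\mathbb S^2}$ and $\D=(1-\Delta)^{1/2}$. Covectors at $y=(x,\omega)\in\Sigma$ are written $k=(\xi,\eta)$, with length $\rho=(\xi^2+|\eta|^2)^{1/2}$. The covector $-\lambda\,dt+k$ is $g$-null for two values $\lambda_\pm(g)$ of $\lambda$. For $g_0$,
\begin{equation}\label{flow}
\lambda_\pm=V\xi\pm\rho,\qquad \{\lambda_\pm,x\}=V\pm\xi/\rho,\qquad\{\lambda_\pm,\xi\}=-V'\xi,\qquad\{\lambda_\pm,\log\rho\}=-V'\xi^2/\rho^2 .
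\end{equation}

A prime on an operator denotes its linearization, and $\Phi_0'\dot b$ is the derivative of $(g_b,0)$ at $b_0$ in the direction $\dot b$. We need two facts about the case $\alpha=0$.

\begin{prop}\label{uems}
Let $u$ solve $E_0'(\Phi_0)u=0$ on $\R\times X$ and be a finite sum of terms $t^je^{zt}u_{jz}(y)$ with smooth $u_{jz}$ and $\Rep z\ge0$. Then $u=\mL_Y\Phi_0+\Phi_0'\dot b$ with a smooth vector field $Y$ and $\dot b\in\C^4$.
\end{prop}

\begin{proof}
The metric and scalar parts decouple. By \cite[Theorem 4.1]{HV}, a metric solution that is polynomial in $t$ has the stated form, and a solution $e^{zt}h(y)$ with $z\neq0$, $\Rep z\ge0$ is the Lie derivative of $g_0$ along a field $e^{zt}Y(y)$. Powers of $t$ are then removed by induction on the degree.

The scalar part solves $(\Box-\mathcal W''(0))\dot\phi=0$, which has no such modes. Indeed, after separation of variables a mode vanishes between the horizons, by integration by parts in static coordinates if $\Rep z>0$ or $z=0$, and by constancy of the Wronskian if $z\in i\R\setminus\{0\}$. It then vanishes beyond the horizons, which are regular singular points of the radial equation.
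\end{proof}

The second fact concerns the Abbott--Deser charges \cite{AD}. For each Killing field $K$ of $g_0$ there is a charge $q_K(u)(t)$, the integral over a sphere $\{t\}\times\{x\}\times\mathbb S^2$ of a linear first-order expression in $u$ with $t$-independent coefficients. For every $u$,
\begin{equation}\label{charge}
\text{flux of }(E_0'(\Phi_0)u)^{\mu\nu}K_\nu\text{ through }[0,1]\times\{x\}\times\mathbb S^2\;=\;q_K(u)(1)-q_K(u)(0).
\end{equation}
The charges vanish on Lie derivatives of $\Phi_0$. On $\Phi_0'\dot b$, the charges of $\partial_t$ and of the three rotations are nonzero multiples of $\dot m$ and of the components of $\dot a$.

We now fix the gauge. With a large constant $\kappa$, let
$$\tilde g^{\mu\nu}=g^{\mu\nu}-\kappa\alpha\,n^\mu n^\nu,\qquad\hat g^{\mu\nu}=g^{\mu\nu}-2\kappa\alpha\,n^\mu n^\nu,$$
$$\Upsilon_\mu(\Phi)=g_{\mu\nu}\tilde g^{\sigma\tau}\big(\Gamma(g)-\Gamma(g_0)\big)^\nu_{\sigma\tau},\qquad (JZ)^{\mu\nu}=\hat g^{\sigma(\mu}\nabla_\sigma Z^{\nu)}-\tfrac12\hat g^{\mu\nu}\nabla_\sigma Z^\sigma .$$
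The scalar component of $JZ$ is zero. For a one-form $\theta$, the \emph{gauge source}, we consider
\begin{equation}\label{P}
P_\alpha(\Phi,\theta):=E_\alpha(\Phi)+J(\Upsilon(\Phi)-\theta)=0 .
\end{equation}
This is the formulation of \cite{KR}, except that our auxiliary metrics tend to $g$ as $\alpha\to0$.

\begin{lemma}\label{prop}
Let $\alpha$ be small and let $\Phi$, close to $\Phi_0$, be a smooth solution of \eqref{P} on $[0,T]\times X$. If the constraints and $\Upsilon(\Phi)=\theta$ hold at $t=0$, then $\Upsilon(\Phi)=\theta$ and $E_\alpha(\Phi)=0$ throughout.
\end{lemma}

\begin{proof}
Let $Z=\Upsilon(\Phi)-\theta$. Diffeomorphism invariance gives
\begin{equation}\label{bianchi}
2\nabla_\mu E^{\mu\nu}=E_\phi\nabla^\nu\phi ,
\end{equation}
so $\nabla_\mu(JZ)^{\mu\nu}=0$. This is a wave equation with principal part $\frac12\hat g^{\sigma\tau}\partial_\sigma\partial_\tau Z^\nu$. At $t=0$ we have $Z=0$ and $0=(JZ)^{0\nu}=\frac12\hat g^{00}\partial_tZ^\nu$. Hence $Z=0$.
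\end{proof}

The condition $\Upsilon(\Phi)=\theta$ at $t=0$ can always be arranged: it is an invertible linear system for the time derivatives of lapse and shift \cite[Section 2.2]{KR}.

We represent a perturbation $u$ by its Cauchy data
$$U=(U_1,U_2)=(ru,n(ru))\in\mH^s:=H^{s+1}\times H^s .$$
On $\Sigma$, the variables $U_\pm=\D U_1\pm iU_2$ identify $\mH^s$ with $H^s(\Sigma,\C^{22})$. We write $\|\cdot\|_s$ for the norm, $\|\cdot\|=\|\cdot\|_0$, and compute all symbols in these variables.

\subsection{A symmetrizer that is smooth in the coupling}

The principal symbol of the linearization of \eqref{P} depends on $\alpha$ and on the $2$-jet $j$ of $\Phi$. We take $(\alpha,j)$ near $(0,j_0)$, where $j_0$ is the jet of $\Phi_0$; the jet $j$ need not solve any equation. In first-order form, the linearization has a generator with principal symbol $-iH$, and $H=\diag(\lambda_+,\lambda_-)$ at $(0,j_0)$. The next proposition refines the construction in \cite{KR}.

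\begin{prop}\label{sym}
If $\kappa$ is large, the following holds for $(\alpha,j)$ near $(0,j_0)$ and $k\neq0$.
\begin{enumerate}
\item[(i)] $H$ is the direct sum of two blocks $H_\pm=\lambda_\pm(g)+\alpha Q_\pm$ with smooth $Q_\pm$. The spectrum of $Q_\pm$ consists of three separated groups, with smooth projections $\pi_1,\pi_2,\pi_3$ of ranks $4,3,4$. On $\ran\pi_1$ and $\ran\pi_3$, $H_\pm$ is a real scalar.
\item[(ii)] There is a smooth Hermitian matrix $S>0$, homogeneous of degree $0$ in $k$, with $SH=H^*S$. At $(0,j_0)$ we have $S=\diag(S_+,S_-)$, and
\begin{equation}\label{par}
\frac d{dt}S_\pm(v,v)\le\gamma_0S_\pm(v,v)
\end{equation}
whenever $v(t)\in\V\otimes\C$ is $g_0$-parallel along a bicharacteristic of $\lambda_\pm$ in $\{\xi=0\}$.
\end{enumerate}
\end{prop}

\begin{proof}
For a spacetime covector $\zeta$ and $u=(h,\dot\phi)$, put $q=g^{\mu\nu}\zeta_\mu\zeta_\nu$ and
$$LY=(\zeta\otimes Y+Y\otimes\zeta,0),\qquad (Bu)_\mu=g^{\sigma\tau}\big(\zeta_\sigma h_{\tau\mu}-\tfrac12\zeta_\mu h_{\sigma\tau}\big),$$
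$$G(u,u)=\tfrac12h_{\mu\nu}h^{\mu\nu}-\tfrac14(\operatorname{tr}h)^2+2\dot\phi^2 .$$
Define $\tilde q,\tilde B$ and $\hat q,\hat B$ in the same way from $\tilde g$ and $\hat g$. Then $GL=B^T$, $\tilde BL=\tilde q$ and $\hat BL=\hat q$.

Replacing $\partial_\mu$ by $\zeta_\mu$ in the principal part of $E_\alpha'$ gives a real bilinear form $\mE=\mE^0+\alpha\mE^1$ on $\V$, with $\mE^0=qG-B^TB$. It is symmetric because \eqref{EL} is variational, and $\mE L=0$ by diffeomorphism invariance. The symbol $\mP=\mE+\hat B^T\tilde B$ of \eqref{P} therefore satisfies
\begin{equation}\label{alg}
\mP L=\tilde q\hat B^T,\qquad L^T\mP=\hat q\tilde B,\qquad\mP|_{\alpha=0}=qG .
\end{equation}

(i) Put $\zeta=-\lambda\,dt+k$. The matrix $-iH$ generates the ordinary differential equation $\mP u=0$ with $\lambda=i\partial_t$. For $\alpha=0$ its solutions are sums of waves $e^{-it\lambda_\pm(g)}v$ with arbitrary $v$. For small $\alpha$ the two spectral subspaces are thus still parametrized by $v=u(0)$. They consist of the functions $e^{-itH_\pm}v$, with $H_\pm=\lambda_\pm(g)+\alpha Q_\pm$ and $Q_\pm$ smooth. Differentiating the equation at $\alpha=0$ gives
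$$Q_\pm=-(\partial_\lambda q)^{-1}G^{-1}\partial_\alpha\mP,\qquad\text{evaluated at }\lambda=\lambda_\pm(g).$$

For this null $\zeta$ let $\V_1=\ran L\subset\V_2=\ker B$. These spaces have dimensions $4$ and $7$. The quotient $\V_2/\V_1$ is represented by $\dot\phi$ and the trace-free symmetric tensors on the screen $\zeta^\perp/\R\zeta$, and $G$ is positive definite on it. Differentiating \eqref{alg} shows that $G^{-1}\partial_\alpha\mP$ preserves $\V_1$ and $\V_2$, and acts as
\begin{equation}\label{three}
-\kappa\,\zeta(n)^2\ \text{ on }\V_1,\qquad G^{-1}\mE^1\ \text{ on }\V_2/\V_1,\qquad-2\kappa\,\zeta(n)^2\ \text{ on }\V/\V_2 .
\end{equation}
The middle operator does not depend on $\kappa$, and $\zeta(n)\neq0$. For large $\kappa$ the three spectra are therefore disjoint. This gives the projections for small $\alpha$. At $\alpha=0$ we have $\ran\pi_1=\V_1$ and $\ran(\pi_1+\pi_2)=\V_2$.

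By \eqref{alg}, $\mP$ has corank at least $4$ at the roots $\lambda$ of $\tilde q$ and of $\hat q$. These roots are real and belong to the first and third group. Hence $H_\pm$ is scalar on these groups.

(ii) Let $u=e^{-itH_\pm}v$ with $v\in\ran\pi_2$ and $\alpha\ne0$. Then $\hat q\tilde Bu=0$ by \eqref{alg}. No exponent of $u$ is a root of $\hat q$, so $\tilde Bu=0$ and $\mE u=0$. Writing $\mE=\lambda^2\mE_2+\lambda\mE_1+\mE_0$, we obtain $\mE_2H_\pm^2+\mE_1H_\pm+\mE_0=0$ on $\ran\pi_2$. On this space consider the Hermitian form
$$S_2=(\partial_\lambda q)^{-1}(\mE_2H_\pm+H_\pm^*\mE_2+\mE_1),$$
with $\partial_\lambda q$ taken at $\lambda_\pm(g)$. The form $S_2H_\pm=(\partial_\lambda q)^{-1}(H_\pm^*\mE_2H_\pm-\mE_0)$ is also Hermitian. At $\alpha=0$ we have $S_2=G>0$ on $\ran\pi_2$. Consequently any sum of positive forms on $\ran\pi_1$ and $\ran\pi_3$ and of a positive multiple of $S_2$ symmetrizes $H_\pm$.

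It remains to choose these forms at $(0,j_0)$. Along a bicharacteristic, $\zeta$ and the flag $\R\zeta\subset\zeta^\perp\subset T^*$ are parallel. The three quotients of this flag have parallel norms, given by the coefficient of $\zeta$, the screen metric and $|g_0^{-1}(\zeta,\cdot)|$. Transport the flag to $\V_1$ by $L$ and to $\V/\V_2$ by $B^{-1}$, and use $G$ on $\V_2/\V_1$. The result is a parallel flag of $\V$ with seven quotients, each with a parallel norm. We make the norms homogeneous of degree $0$ by powers of $\rho$, which is conserved on $\{\xi=0\}$.

Split the flag smoothly into summands contained in the spaces $\ran\pi_i$, and write $v=v_1+\dots+v_7$ in increasing order. Parallel transport is triangular, and isometric on the diagonal. Hence $S_\pm(v,v)=\sum_l\delta^{-2l}|v_l|^2$ satisfies $\frac d{dt}S_\pm(v,v)\le C\delta S_\pm(v,v)$. Fix $\delta$ with $C\delta\le\gamma_0$. For nearby $(\alpha,j)$ use the form
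$$S_\pm(\pi_1v,\pi_1v)+\delta^{-8}S_2(\pi_2v,\pi_2v)+S_\pm(\pi_3v,\pi_3v).\qedhere$$
\end{proof}

\begin{coro}\label{unique}
Let $\Phi$ be smooth and $(\alpha,j)$ uniformly close to $(0,j_0)$. A smooth solution $u$ of the homogeneous linearization of \eqref{P} on $[0,\infty)\times X$ with zero Cauchy data vanishes.
\end{coro}

\begin{proof}
The construction of a symmetrizer works equally if $dt$ is replaced by a covector from any fixed compact set of timelike covectors. This gives local uniqueness across hypersurfaces with such conormals, by Holmgren's change of variables: after the hypersurface is bent, the solution has compact support on the new time slices, and the energy estimate for symmetrizable systems \cite[Chapter 5]{Ta} applies.

Extend $u$ by zero to $t<0$, and sweep the domain by the level sets of $t+h(x)$. Here $h\ge0$ vanishes outside the collars, $xh'\ge0$, and $h\to\infty$ at $x_\pm$. The conormals are positive combinations of $dt$ and $\operatorname{sgn}(x)\,dx$, the latter occurring only on the collars. After normalization they lie in a compact set of timelike covectors.
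\end{proof}

\subsection{Energy estimates}

Consider a linear second-order system on $\R\times\Sigma$ whose principal symbol is $\mP$, evaluated at $(\alpha,j(y))$. Write it as $U_t=A^\circ U$ and put
$$A=A^\circ-\chi\D\chi ,$$
where the absorbing term acts on $(U_1,U_2)$. It does not change the equation on $X$. Let $A_0$ belong to the linearization of \eqref{P} at $\alpha=0$, $\Phi_0$, $\theta=0$. We call $A$ \emph{$\delta$-close} if $|\alpha|\le\delta$ and if $j$ and the lower-order coefficients are within $\delta$ of those of $A_0$ in $C^2$.

We use the para-differential calculus of \cite{Me,Ta}, transferred to $\Sigma$ by a partition of unity, and write $T_a$ for the operator with symbol $a$. Let $A^\flat$ arise from $A$ by replacing the products in $A-A_0$ with para-products. If $[A]_s$ is the $H^s$ norm of the coefficients of $A-A_0$, then
\begin{equation}\label{flat}
\|(A-A^\flat)U\|_s\le C_s[A]_s\|U\|_3 .
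\end{equation}

\begin{prop}\label{energy}
There are $\delta_0>0$ and an integer $s_0\ge6$ with the following property. For each $\delta_0$-close $A$ and $s\ge s_0$ there is an inner product $(\cdot,\cdot)_s$, whose norm $|\cdot|_s$ is uniformly equivalent to $\|\cdot\|_s$, such that
\begin{equation}\label{ea}
2\Rep(A^\flat U,U)_s\le-4|U|_s^2+C_s\big(\|A^\flat U\|_{s-1}^2+\|U\|_{s-1}^2\big).
\end{equation}
If $A$ is $\delta_s$-close, with $\delta_s>0$ depending on $s$, then also
\begin{equation}\label{eb}
2\Rep(A^\flat U,U)_s\le|U|_s^2+C_s\|U\|_{s-1}^2 .
\end{equation}
\end{prop}

\begin{proof}
On $X$ the equation belonging to $A_0$ is the tensor wave equation of $g_0$, up to terms of order zero. Write the Levi-Civita connection as $d+\Gamma$. By \eqref{g0}, the function $\tilde u=ru$ satisfies
$$n^2\tilde u=\Delta\tilde u-V'n\tilde u+2r^2g_0^{\mu\nu}\Gamma_\mu\partial_\nu\tilde u+\text{terms of order zero}.$$
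Hence, over $X$ and modulo order $-1$, the diagonal blocks of $A_0^\circ$ are
\begin{equation}\label{blocks}
\big(-V\partial_x-\tfrac12V'\mp i\D\big)-\Op\big(\tfrac12V'\xi^2/\rho^2+\Gamma(n\pm k/\rho)\big).
\end{equation}
The first bracket is skew-adjoint, and $n\pm k/\rho$ is the velocity of the ray. The off-diagonal blocks have order zero.

Choose a positive, invertible, self-adjoint operator $\mS_0$ with principal symbol $S_0=S(0,j_0)$. An off-diagonal term $S_{-1}$ of order $-1$ in $\mS_0$ contributes $i[H,S_{-1}]$ to the symbol of $\mS_0A_0^\circ+A_0^{\circ*}\mS_0$. Since $\lambda_+-\lambda_-=2\rho$, we can and do make this symbol block diagonal. Following \cite[Section 4]{Sr}, set
$$\mS=\mS_0+\tfrac12\big(T_{S-S_0}+T_{S-S_0}^*\big),\qquad(U,U')_s=\langle\mS\D^sU,\D^sU'\rangle .$$
The norm of $T_{S-S_0}$ on $L^2$ is $O(\delta_0)$, so $\mS$ is uniformly positive.

Omit the absorption for a moment. Because $SH=H^*S$, the calculus for $C^2$ symbols shows that $\mS\D^sA^\flat\D^{-s}$ plus its adjoint equals $T_{\beta+s\beta_1}$ modulo order $-1$. Here $\beta,\beta_1$ are Hermitian symbols of order zero and class $C^1$. They are independent of $s$ and depend continuously on the coefficients. For $A_0$, \eqref{flow}, \eqref{par} and \eqref{blocks} give
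$$\beta_1=-2V'\frac{\xi^2}{\rho^2}S_0,\qquad\beta\le\gamma_0S_0\quad\text{over }X\text{ at }\xi=0 .$$
By compactness, $\beta+s\beta_1\le2\gamma_0S_0$ over $X$ for $s\ge s_0$. For $\delta_s$-close $A$ it follows that
\begin{equation}\label{beta}
\beta+s\beta_1\le3\gamma_0S\quad\text{over }X,
\end{equation}
and that $\beta+s\beta_1\le4\gamma_0S+C_s\chi^2$ over $\Sigma$. Moreover, $\lambda_\pm=0$ implies $\xi\neq0$. Hence $\beta_1\le-c+C(H^*H/\rho^2+\chi^2)$ for all $\delta_0$-close $A$, if $\delta_0$ is small. After increasing $s_0$,
$$\beta+s\beta_1\le-6S+Cs\,(H^*H/\rho^2+\chi^2).$$

Conjugating $\chi\D\chi$ by a power of $\D$ changes it by $\chi$ times an operator of order zero, plus an operator of order $-1$. The commutator $[\mS,\chi\D^{1/2}]$ has order $-\frac12$. Therefore
\begin{equation}\label{abs}
\Rep(\chi\D\chi U,U)_s\ge c\|\chi U\|_{s+1/2}^2-C_s\|U\|_{s-1/2}^2 .
\end{equation}
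Now apply G\r{a}rding's inequality to the two symbol bounds on $\Sigma$. The terms $\|\chi U\|_s^2$ are absorbed by \eqref{abs}, the term $H^*H/\rho^2$ yields $\|A^\flat U\|_{s-1}^2$, and $\|U\|_{s-1/2}^2$ is treated by interpolation.
\end{proof}

\begin{coro}\label{fred}
Let $A$ be $\delta_0$-close with smooth, time-independent coefficients, and let $s\ge s_0$. Then $A$ generates a strongly continuous semigroup on $\mH^s$, and
\begin{align}
\|U\|_s&\le C\big(\|(A-z)U\|_s+(1+|z|)\|U\|_{s-1}\big),\qquad\Rep z\ge-1,\label{star}\\
\|U\|_s&\le C_s\big(\|AU\|_s+(1+[A]_s)\|U\|_3\big).\label{tame}
\end{align}
Here $C$ depends only on $s$ and a bound for $[A]_s$. For $\Rep z>-1$, $A-z$ is Fredholm of index zero on its maximal domain, the resolvent is meromorphic, and all generalized eigenvectors are smooth. If $U\in\mH^{s_0}$ and $(A-z)U$ is smooth, then $U$ is smooth.
\end{coro}

\begin{proof}
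The estimates follow from \eqref{flat} and \eqref{ea}. Smooth functions are dense in the maximal domain of a first-order operator, by Friedrichs' lemma. By \eqref{ea}, the real parts of $A$ and of its adjoint are bounded above, so $A$ is a generator. By \eqref{star}, $A-z$ is semi-Fredholm, and it is invertible for large $z$. Hence the index is zero and the resolvent is meromorphic.

The resolvents for different $s$ agree for large $z$, and thus everywhere. The spectral projections have finite rank and preserve the dense subspace $C^\infty$, so their ranges are smooth. The last claim follows by applying the reduced resolvent.
\end{proof}

For smooth coefficients it is convenient to work on $L^2$ with
$$\hat A=\mS^{1/2}\D^sA\D^{-s}\mS^{-1/2}.$$
Over $X$ its principal symbol is $-i\hat H$, where $\hat H$ is Hermitian and close to $\diag(\lambda_+,\lambda_-)$. Let $\psi,\psi_1$ be outflow cut-offs with $\psi_1=1$ near $\operatorname{supp}\psi$. The operator $\psi[\psi,\hat A]$ has principal symbol $\psi\psi'\partial_\xi\hat H\le0$, because $|V|>1$ on the collars. The sharp G\r{a}rding inequality for systems gives
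\begin{equation}\label{cut}
\Rep\langle\psi\hat AW,\psi W\rangle\le\Rep\langle\hat A\psi W,\psi W\rangle+C\|\psi_1W\|_{-1/2}^2+C\|W\|_{-1}^2 .
\end{equation}

\section{Dissipativity}

Write $p=(\alpha,b)$ and $p_0=(0,b_0)$. Let $\Phi_p$ be the family of Theorem \ref{main}(i), with $\Phi_p-\Phi_0$ extended to $\Sigma$. If $f'(0)=0$, then $(g_b,0)$ solves \eqref{EL} for all $\alpha$, and we take $\Phi_p=(g_b,0)$. Put $\theta_p=\Upsilon(\Phi_p)$, and let $A_p$ belong to the linearization of \eqref{P} at $(\Phi_p,\theta_p)$. We fix an integer $s\ge s_0$. All statements hold uniformly for $p$ in a sufficiently small neighbourhood of $p_0$, and $o(1)$ refers to $p\to p_0$.

By \eqref{flow}, the trapped set of $\lambda_\pm$ is $\{x=\xi=0\}$ and its unstable manifold is $\{\xi=0\}$. We first describe how the speeds split near this manifold.

\begin{lemma}\label{split}
For $y$ near $X$ and $|\xi|\le|\eta|$ we have $\hat H=\sum_i\lambda_i\varpi_i$, where the real numbers $\lambda_i$ and the orthogonal projections $\varpi_i$ are smooth in $(p,y,k)$. For $i\ne l$, the difference $\lambda_i-\lambda_l$ either has no zeros or is $\alpha$ times a smooth function without zeros.
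\end{lemma}

\begin{proof}
By Proposition \ref{sym} only $\ran\pi_2$ has to be considered. If $f'(0)=0$, then $\mE=\mE^0$ on the background. An eigenvector in $\ran\pi_2$ satisfies $\mE^0v=0$ and $\tilde Bv=0$. If $q\neq0$, the first equation gives $v\in\ran L$, and the second gives $\tilde q=0$, which is excluded. So $H_\pm=\lambda_\pm(g_b)$ on $\ran\pi_2$.

Let $f'(0)\ne0$. It suffices to show that the middle operator in \eqref{three} has simple eigenvalues at $p_0$. At $\phi\equiv0$ the form $\mE^1$ only couples $h$ to $\dot\phi$, since $\mathcal G$ with a constant coefficient does not contribute to \eqref{EL}. For $h$ trace-free on the screen, the symbol of the linearized Ricci tensor vanishes, and that of $\mathcal G$ is $-4R^{\mu\sigma\nu\tau}\zeta_\mu\zeta_\nu h_{\sigma\tau}$. On the screen, the tidal tensor $R^{\mu\sigma\nu\tau}\zeta_\mu\zeta_\nu$ of Schwarzschild--de Sitter has the eigenvalues $\pm3m_0|\eta|^2/r^5\neq0$. In a $G$-orthonormal basis, the middle operator is therefore
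$$\begin{pmatrix}0&v\\v^T&0\end{pmatrix},\qquad0\ne v\in\R^2 .$$
Its eigenvalues are $0$ and $\pm|v|$.
\end{proof}

The next lemma gives a substitute for $D_x=-i\partial_x$. Its symbols have a finite, but arbitrarily high, number of derivatives. This suffices, since only finitely many symbol seminorms enter the estimates below.

\begin{lemma}\label{Xi}
There are uniformly bounded operators $\Xi$ of order one and $M$ of order zero such that $[\Xi,\hat A_p]+M\Xi$ is uniformly of order zero over the interior of $X$. The principal symbol $\tilde\xi$ of $\Xi$ is Hermitian. As $p\to p_0$, it tends to $\xi$, and the principal symbol of $M$ tends to $V'$, together with derivatives.
\end{lemma}

\begin{proof}
On the cosphere bundle, $\{x=\xi=0\}$ is a compact invariant manifold for the flow of $\lambda_\pm$. The flow on it is the geodesic flow of the round sphere, and the normal exponents are $\pm V'(0)=\pm1$. It is thus normally hyperbolic to every order. By \cite[Theorem 4.1]{HPS}, applied with $p$ as an additional variable, its local unstable manifold persists for the flow of each $\lambda_i$, with any prescribed finite regularity jointly in $p$.

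Since $V\ne0$ for $x\neq0$, the flow extends this manifold in finite time to an invariant graph $\{\xi=\xi_i(x,\omega,\eta)\}$ over a neighbourhood of $X$. Here $\xi_i$ is homogeneous of degree one and $\xi_i/|\eta|=o(1)$. At $\alpha=0$, coinciding eigenvalues have the same graph.

Let $\chi_1$ be a function of $\xi/|\eta|$ that equals $1$ near zero and is supported in $|\xi|<|\eta|$. Set
$$\tilde\xi=\xi-\chi_1\sum_i\xi_i\varpi_i ,$$
with the second term cut off outside a neighbourhood of $X$. Let $\Xi^0=D_x+\Op(\tilde\xi-\xi)$. Since $\tilde\xi$ and $\hat H$ commute, $[\Xi^0,\hat A_p]$ has order one over $X$. Denote its principal symbol there by $R$.

Suppose that $\tilde\xi$ and $\hat H$ commute with a smooth projection $\varpi$ and act on its range as scalars $\mu$ and $\lambda$. Then
\begin{equation}\label{diagonal}
\varpi R\varpi=\{\lambda,\mu\}\varpi .
\end{equation}
To see this, conjugate microlocally by an elliptic operator of order zero that makes $\varpi$ constant. The off-diagonal blocks of both operators then have order zero, and their products do not contribute to $R$. The blocks on $\ran\varpi$ are principally scalar.

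We use \eqref{diagonal} twice. First take $\varpi=\varpi_i$. Where $\chi_1=1$, invariance of the graph gives
$$\varpi_iR\varpi_i=-c_i(\xi-\xi_i)\varpi_i,\qquad c_i=V'+o(1).$$
Next let $\alpha=0$, and let $\varpi$ project onto the whole eigenspace of $\lambda_+(g_b)$ or of $\lambda_-(g_b)$. Then \eqref{diagonal} shows that $\varpi_iR\varpi_l=0$ at $\alpha=0$ whenever $i\neq l$ belong to the same sign. By Lemma \ref{split}, all quotients
$$\frac{\varpi_iR\varpi_l}{\lambda_i-\lambda_l},\qquad i\neq l,$$
are therefore symbols of order zero, uniformly up to $\alpha=0$.

Consequently there is a uniformly bounded symbol $e$ of order zero such that $-i[e,\hat H]$ cancels the off-diagonal blocks of $R$. Put $\Xi=\Xi^0+\Op(\chi_1e)$. Where $\chi_1=1$, the principal symbol of $[\Xi,\hat A_p]$ is $-(\sum_ic_i\varpi_i)\tilde\xi$. Elsewhere $\tilde\xi$ is elliptic, and this principal symbol is $-V'\xi+o(1)\rho$. Division by $\tilde\xi$ defines $M$.
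\end{proof}

We come to the central estimate. In contrast to \eqref{star}, its error term does not grow with $z$.

\begin{prop}\label{gap}
For smooth $U$ and $\Rep z\ge-\gamma_0$,
\begin{equation}\label{gapest}
\|U\|_s\le C\big(\|(A_p-z)U\|_{s+1}+\|U\|_{s-1}\big),
\end{equation}
with $C$ independent of $z$ and $p$.
\end{prop}

\begin{proof}
Let $(\hat A_p-z)U=F$. We have to show $\|U\|\le C(\|F\|_1+\|U\|_{-1})$. By \eqref{beta}, the principal symbol of $\hat A_p+\hat A_p^*$ is at most $3\gamma_0$ over $X$. Fix $\psi,\psi_1$ as in \eqref{cut}.

\emph{Step 1: a bound for $\Xi U$.} The function $W=\Xi U$ solves
$$(\hat A_p-M-z)W=\Xi F-([\Xi,\hat A_p]+M\Xi)U .$$
Over $X$, the operator on the left plus its adjoint has principal symbol at most $5\gamma_0-2V'+o(1)$. By \eqref{flow}, conjugation with $\D^{-1/2}$ adds at most $V'+o(1)$. In both cases the symbol is at most $-\nu_0/2$. We apply \eqref{cut} and G\r{a}rding's inequality, first to $W$ with the cut-off $\psi$, and then to $\D^{-1/2}W$ with the cut-off $\psi_1$. This yields
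\begin{align*}
\|\psi W\|&\le C\big(\|F\|_1+\|U\|+\|\psi_1W\|_{-1/2}\big),\\
\|\psi_1W\|_{-1/2}&\le C\big(\|F\|_1+\|U\|+\|W\|_{-1}\big).
\end{align*}
Hence
\begin{equation}\label{step1}
\|\psi\Xi U\|\le C(\|F\|_1+\|U\|).
\end{equation}

\emph{Step 2: $U$ does not concentrate at $x=0$.} For small $\delta>0$ let $e_\delta=\delta^2/(\delta^2+x^2)$ on $X$, extended smoothly with $0\le e_\delta\le C\delta^2$ off $X$. From now on $C$ does not depend on $\delta$, while the neighbourhood of $p_0$ does.

The function $h=\delta\psi\arctan(x/\delta)$ satisfies $|h|\le2\delta\psi$ and $h'\ge e_\delta-C\delta$. The principal symbol of $i[\Xi,h]$ is $h'\partial_\xi\tilde\xi=h'+o(1)$. Since $\Xi^*-\Xi$ is bounded,
$$|\langle[\Xi,h]U,U\rangle|\le C\delta\|U\|\big(\|\psi\Xi U\|+\|U\|\big).$$
G\r{a}rding's inequality and \eqref{step1} now give
\begin{equation}\label{step2}
\langle e_\delta U,U\rangle\le C\delta\big(\|U\|^2+\|F\|_1^2\big)+C_\delta\|U\|_{-1/2}^2 .
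\end{equation}

\emph{Step 3: a weight that decreases along the outgoing flow.} Let $w=(\delta^2+x^2)^{-1/4}$ on $X$, extended smoothly with a positive lower bound independent of $\delta$. At points over $X$ where $\psi\xi=0$, \eqref{nu} and \eqref{flow} give
$$\{\lambda_\pm,\log w\}=-\frac{x(V\pm\xi/\rho)}{2(\delta^2+x^2)}\le-\frac{\nu_0}2(1-e_\delta).$$
Recall that $5\gamma_0=\nu_0/4$, and that $w\le\delta^{-1/2}$ on $X$. By compactness and continuity in $p$, the principal symbol of $w\hat A_p+\hat A_p^*w+2\gamma_0w$, with the absorption omitted, is everywhere bounded by
$$-\frac{\nu_0}8w+\frac{\nu_0}2\delta^{-1/2}e_\delta+C_\delta\big(\psi^2\tilde\xi^2/\rho^2+\chi^2\big).$$
The absorption controls the term $\chi^2$ as in \eqref{abs}. Thus, with $c>0$ independent of $\delta$,
$$c\|U\|^2\le C_\delta\|F\|\|U\|+C\delta^{-1/2}\langle e_\delta U,U\rangle+C_\delta\big(\|\psi\Xi U\|_{-1}^2+\|U\|_{-1/2}^2\big).$$
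By interpolation, the last bracket is at most $C(\|\psi\Xi U\|+\|U\|)\|U\|_{-1}$. Insert \eqref{step1} and \eqref{step2}, and fix $\delta$ with $C\delta^{1/2}\le c/2$. Young's inequality completes the proof.
\end{proof}

The equation $zU=A_pU-(A_p-z)U$ gives $|z|\|U\|_{s-1}\le C\|U\|_s+\|(A_p-z)U\|_{s-1}$. So the last term in \eqref{gapest} can be dropped for large $|z|$. In particular, the eigenvalues of $A_p$ with $\Rep z\ge-\gamma_0$ lie in a fixed disc.

Choose $\gamma\in(0,\gamma_0)$ such that $A_0$ has no eigenvalue with $-\gamma\le\Rep z<0$. Let $\Pi_p$ be the spectral projection of $A_p$ for $\Rep z>-\gamma$, and $\mZ_p$ its range.

\begin{coro}\label{lin}
We have
\begin{equation}\label{lindecay}
\|e^{tA_p}(1-\Pi_p)U\|_s\le Ce^{-\gamma t}\|U\|_{s+3},\qquad t\ge0 .
\end{equation}
The projections $\Pi_p$ are uniformly bounded on $\mH^s$ and converge strongly to $\Pi_{p_0}$ as $p\to p_0$. The spaces $\mZ_p$ have bounded dimension, and $\|U\|_l\le C_l\|U\|_s$ on $\mZ_p$ for every $l$.
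\end{coro}

\begin{proof}
On compact subsets of $\{\Rep z>-1\}$ that contain no eigenvalue of $A_0$, the resolvents of $A_p$ are uniformly bounded. Otherwise \eqref{star} and Rellich's theorem would produce an eigenvector of $A_0$. The resolvent identity then gives strong convergence, and the claims on $\Pi_p$ follow.

For \eqref{lindecay}, take $z_0>z_1$ large and write
$$e^{tA_p}U=\frac1{2\pi i}\int_{\Rep z=z_1}\frac{e^{zt}}{(z_0-z)^2}(z-A_p)^{-1}(z_0-A_p)^2U\,dz .$$
By Proposition \ref{gap}, the contour can be moved to $\Rep z=-\gamma$. The residues add up to $e^{tA_p}\Pi_pU$.

The operators $A_p\Pi_p$ are uniformly bounded on $\mH^s$. On an invariant subspace of $\mZ_p$ of dimension $d$, a product of $d$ factors $A_p-z_i$ with bounded $z_i$ vanishes. Applying \eqref{star} $d$ times, with interpolation, gives $\|U\|_l\le C_{l,d}\|U\|_s$ on this subspace. Suppose that such subspaces with $d=\dim\mZ_{p_0}+1$ existed along a sequence $p\to p_0$. A subsequence of their orthonormal bases would converge to $d$ orthonormal vectors in $\mZ_{p_0}$, which is impossible. Hence $\dim\mZ_p\le\dim\mZ_{p_0}$, and the last claim follows.
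\end{proof}

The space $\mZ_p$ may contain growing modes. We show that those which satisfy the gauge condition come from diffeomorphisms and from changes of $b$. Let $u[U]$ be the perturbation on $[0,\infty)\times X$ with Cauchy data $e^{tA_p}U$. Write $\Upsilon_p'$ for the linearization of $\Upsilon$ at $\Phi_p$, and $\Phi_p'\dot b=\partial_b\Phi_p\cdot\dot b$.

\begin{prop}\label{modes}
For each $U\in\mZ_p$ there are $\dot b$ and a smooth vector field $Y$ on $[0,1]\times X$ with $|\dot b|+\|Y\|_{C^l}\le C_l\|U\|_s$ for all $l$, such that $v=\mL_Y\Phi_p+\Phi_p'\dot b$ satisfies $\Upsilon_p'v=0$. The Cauchy data of $v$ at $t=0$ differ from $U$ in $\mH^s(X)$ by at most
$$C\|\Upsilon_p'u[U]\|_{L^2([0,1]\times X)} .$$
\end{prop}

\begin{proof}
Consider $K_p(Y,\dot b)=\mL_Y\Phi_p+\Phi_p'\dot b$ as a map $H^1([0,1]\times X)\times\C^4\to L^2$. It is norm continuous in $p$, and has closed range by Korn's inequality. At $p_0$ its kernel consists of the four Killing fields with $\dot b=0$, as the charges $q_K$ show. By stationarity and equivariance of the family, this kernel continues to a four-dimensional subspace of $\ker K_p$.

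Therefore $K_p$ is uniformly bounded below on a fixed complement of $\ker K_{p_0}$, and attains its whole range there. Second derivatives of $Y$ can be expressed through first derivatives of $\mL_Yg$ and lower-order terms. Hence smooth elements of the range have smooth preimages, with uniform bounds.

Let $\mT_p$ be the set of $U\in\mH^s$ such that $\Upsilon_p'u[U]=0$ and every forward time translate of $u[U]$ restricts to an element of $\ran K_p$. It is a closed subspace invariant under $e^{tA_p}$. It is thus invariant under the resolvent, for large $z$ and then by analytic continuation, and so under $\Pi_p$. It suffices to prove
\begin{equation}\label{dist}
\operatorname{dist}(U,\mZ_p\cap\mT_p)\le C\|\Upsilon_p'u[U]\|_{L^2([0,1]\times X)},\qquad U\in\mZ_p .
\end{equation}

If \eqref{dist} fails, there are $p\to p_0$ and unit vectors $U_p\in\mZ_p$, orthogonal to $\mZ_p\cap\mT_p$, for which the norm on the right tends to zero. By Corollary \ref{lin} a subsequence converges to a unit vector $U\in\mZ_{p_0}$. We have $\Upsilon_{p_0}'u[U]=0$, for all $t$ by analyticity. Hence $E_0'(\Phi_0)u[U]=0$, and Proposition \ref{uems} gives $u[U]=\mL_Y\Phi_0+\Phi_0'\dot b$.

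Let $Y_p$ solve
$$\Upsilon_p'(\mL_{Y_p}\Phi_p+\Phi_p'\dot b)=0$$
on $[0,\infty)\times X$, with the Cauchy data of $Y$. This is a wave equation with principal symbol $\tilde q$. The field $\mL_{Y_p}\Phi_p+\Phi_p'\dot b$ solves the linearization of \eqref{P}, and its Cauchy data tend to $U$ in $C^\infty(X)$. Extend them to $\tilde U_p$ on $\Sigma$ with $\tilde U_p\to U$. Corollary \ref{unique} gives $\tilde U_p\in\mT_p$. So $\Pi_p\tilde U_p\in\mZ_p\cap\mT_p$ tends to $U$ and is orthogonal to $U_p$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

We prove part (ii), and may assume $s\ge s_0$. The solution is built on a sequence of time intervals of geometrically growing length. At the end of each interval a gauge source removes the growing modes, and $b$ is updated. The next proposition describes one step.

\begin{prop}\label{step}
There are $N>s+3$ and $\vartheta>0$ such that the following holds for $p=(\alpha,b)$ near $p_0$ and small $\eps>0$. Consider smooth Cauchy data for $\Phi$ on $X$ that satisfy the constraints and $\Upsilon(\Phi)=\theta_p$. Suppose that the data $U$ of $\Phi-\Phi_p$ obey
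\begin{equation}\label{hyp}
\|U\|_{\mH^s(X)}\le\eps,\qquad\|U\|_{\mH^N(X)}\le\eps^{-4/\gamma}.
\end{equation}
Let $T=\vartheta\log(1/\eps)$. Then there are $p'=(\alpha,b')$ and a smooth solution of \eqref{EL} on $[0,T+1]\times X$ with these data such that:
\begin{enumerate}
\item[(i)] $|b'-b|+\|U(t)\|_{\mH^s(X)}\le\eps^{1/2}$ for $0\le t\le T+1$;
\item[(ii)] $\Upsilon(\Phi)=\theta_p$ near $t=0$, and $\Upsilon(\Phi)=\theta_{p'}$ near $t=T+1$;
\item[(iii)] the data of $\Phi-\Phi_{p'}$ at $t=T+1$ satisfy \eqref{hyp} with $\eps^{1+\gamma\vartheta/2}$ in place of $\eps$.
\end{enumerate}
\end{prop}

This implies the theorem. Complete the given initial data by the lapse and shift of $\Phi_p$, and choose their time derivatives so that $\Upsilon(\Phi)=\theta_p$. Then \eqref{hyp} holds with $\eps_0=C\eps$. Iterate Proposition \ref{step} with $\eps_{i+1}=\eps_i^{1+\gamma\vartheta/2}$. By (i) the parameters stay near $p_0$ and converge, with $|b_\infty-b|\le C\eps^{1/2}$.

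Consecutive pieces solve the same equation \eqref{P} near their common non-characteristic boundary and have the same Cauchy data there. So they join smoothly. On the $i$-th interval the left side of \eqref{decay} is at most $C\eps_i^{1/2}$, while $t\le C\log(1/\eps_i)$. Thus $\eps_i^{1/4}\le e^{-ct}$, and \eqref{decay} follows.

To prove Proposition \ref{step} we work on $\Sigma$. We solve $P_\alpha(\Phi_p+u,\theta)=P_\alpha(\Phi_p,\theta_p)$ for $u_{tt}$ by the implicit function theorem, pass to first-order form and add the absorption. The result is an equation
\begin{equation}\label{nl}
U_t=\mN_p(U,\theta),\qquad\mN_p(0,\theta_p)=0,\qquad\partial_U\mN_p(0,\theta_p)=A_p,
\end{equation}
which coincides with \eqref{P} on $X$. Let $[\theta]_l$ be the $C^{l+2}$ norm of $\theta-\theta_p$ in $(t,y)$.

\begin{lemma}\label{nle}
For each integer $l\ge s_0$ there is $\mu>0$ with the following property. If $\theta$ is smooth and $|p-p_0|+[\theta]_l\le\mu$, then smooth data give rise to a smooth solution of \eqref{nl}, which exists as long as $\|U\|_{s_0}\le\mu$ and satisfies
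\begin{equation}\label{nlest}
\frac d{dt}|U|_l^2\le2|U|_l^2+C_l\big(\|U\|_{s_0}^2+[\theta]_l^2\big).
\end{equation}
Here $|\cdot|_l$ is the norm of Proposition \ref{energy} for $A(t)=\partial_U\mN_p(U(t),\theta(t))$.
\end{lemma}

\begin{proof}
The operator $A(t)$ is $C\mu$-close. Apart from the absorption, $\mN_p$ is a smooth function of $y$, of the $1$-jet of $\theta$, and of the spatial derivatives of $U_1$ and $U_2$ up to orders two and one. Bony's paralinearization theorem \cite[Chapter 3]{Ta} therefore gives
$$\|\mN_p(U,\theta)-A(t)^\flat U\|_l\le C_l\big(\mu\|U\|_l+\|U\|_{l-1}+[\theta]_l\big).$$
The operator $\partial_t\mS$ is the self-adjoint part of $T_{\partial_tS}$, so its norm on $L^2$ is $O(\mu)$; compare \cite[Section 2.3]{Sr}. Now \eqref{eb} and interpolation give \eqref{nlest}.

At any higher order, \eqref{ea} gives the same inequality with a larger constant in place of $2$, without further smallness. Existence, smoothness and continuation follow from these estimates by Friedrichs mollification, as in \cite[Chapter 5]{Ta}.
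\end{proof}

What matters is that the growth rate in \eqref{nlest} does not depend on $l$. Using the estimate first for $s_0$ and then for $l$, we find $C_1\ge1$, independent of $l$, such that for $\theta=\theta_p$
\begin{equation}\label{growth}
\|U(t)\|_l\le C_le^{C_1t}\|U(0)\|_l .
\end{equation}
The same bound holds for $e^{tA_p}$.

\begin{proof}[Proof of Proposition \ref{step}]
Define $\vartheta$ by $(2C_1+\gamma)\vartheta=\frac12$, and choose $N$ so large that
$$\iota:=\frac{3(1+4/\gamma)}{N-s}<\frac{\gamma\vartheta}4 .$$
Then restrict $p$ so that Lemma \ref{nle} applies for $l\le N$. Put
$$d=\eps^{1-\iota-C_1\vartheta},\qquad d_1=\eps^{1+\gamma\vartheta-\iota}.$$
We have $d^2\le d_1\le d\le\eps^{5/8}$.

Extend the data to $\Sigma$. By interpolation, $\|U(0)\|_{s+3}\le C\eps^{1-\iota}$. We first solve \eqref{nl} with $\theta=\theta_p$. By \eqref{growth} the solution exists on $[0,T+1]$ and is $O(d)$ in $\mH^{s+3}$. Since $\|\mN_p(U,\theta_p)-A_pU\|_s\le C\|U\|_{s+3}^2$, Duhamel's formula shows that it differs from $e^{tA_p}U(0)$ by $O(d^2)$ in $\mH^s$. With $U_*=e^{TA_p}\Pi_pU(0)\in\mZ_p$, \eqref{lindecay} gives
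\begin{equation}\label{close}
\|U(T+t)-e^{tA_p}U_*\|_s\le Cd_1\quad(0\le t\le1),\qquad\|U_*\|_s\le Cd .
\end{equation}

By Lemma \ref{prop}, $\Upsilon(\Phi_p+u)=\Upsilon(\Phi_p)$ on $X$, so $\Upsilon_p'u=O(d^2)$. Together with \eqref{close} this gives $\|\Upsilon_p'u[U_*]\|_{L^2([0,1]\times X)}\le Cd_1$. Proposition \ref{modes}, translated to $[T,T+1]$, provides $Y$ and $\dot b$ of size $O(d)$, which we may take real. The field $\mL_Y\Phi_p+\Phi_p'\dot b$ satisfies the linearized gauge condition, and its data at $t=T$ are within $Cd_1$ of $U(T)$ in $\mH^s(X)$.

We keep the solution on $[0,T]$ and replace it on $[T,T+1]$. Let $\chi_2(t)$ equal $1$ near $T$ and $0$ for $t\ge T+\frac12$. Set $b'=b+\dot b$ and, on $X$,
$$v=\mL_{\chi_2Y}\Phi_p+\Phi_p'\dot b,\qquad\theta=\theta_p+\Upsilon_p'v+(1-\chi_2)\big(\theta_{p'}-\theta_p-\Upsilon_p'\Phi_p'\dot b\big).$$
Then $\theta=\theta_p$ near $T$ and $\theta=\theta_{p'}$ near $T+1$. The last bracket is $O(d^2)$, and $[\theta]_N\le Cd$ after extension of $\theta-\theta_p$ to $\Sigma$. Solve \eqref{nl} with this source. By Lemma \ref{nle} the solution remains $O(d)$ in $\mH^{s+3}$, and by Lemma \ref{prop} it solves \eqref{EL} on $X$. This proves (i) and (ii).

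On $X$ we have $E_\alpha'(\Phi_p)v=0$. So $v$ solves the linearization of \eqref{P} with linearized source $\Upsilon_p'v$. Duhamel's formula and Corollary \ref{unique} show that the data of $u-v$ at time $T+1$ are $O(d_1+d^2)$ in $\mH^s(X)$. At that time $v=\Phi_p'\dot b=\Phi_{p'}-\Phi_p+O(d^2)$. Hence the data of $\Phi-\Phi_{p'}$ are bounded in $\mH^s(X)$ by
$$Cd_1\le\eps^{1+\gamma\vartheta/2}.$$
Finally, \eqref{nlest} with $l=N$ bounds them in $\mH^N(X)$ by
$$Ce^T\eps^{-4/\gamma}=C\eps^{-4/\gamma-\vartheta}\le\eps^{-4/\gamma-2\vartheta}=\big(\eps^{1+\gamma\vartheta/2}\big)^{-4/\gamma}.$$
This is (iii).
\end{proof}

\section{A family of black holes with scalar hair}

It remains to prove Theorem \ref{main}(i) for $f'(0)\ne0$. We solve the stationary gauge-fixed equations up to a finite-dimensional error, and then use conservation laws to show that the error vanishes.

By the \emph{fluxes} of a stationary field $F=(F^{\mu\nu},F_\phi)$ we mean those of $F^{\mu\nu}K_\nu$ through $[0,1]\times\{x\}\times\mathbb S^2$, where $K$ is $\partial_t$ or a rotation. We call $F$ \emph{admissible} if it is smooth on $X$ and if, with respect to $g_0$, both $\nabla_\mu F^{\mu\nu}$ and all fluxes vanish.

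\begin{lemma}\label{exact}
Every admissible $F$ equals $E_0'(\Phi_0)u$ for a smooth stationary $u$ on $X$.
\end{lemma}

\begin{proof}
We first solve the linearized constraints $(E_0'(\Phi_0)u)^{0\nu}=F^{0\nu}$ on $\{0\}\times X$. On the closed manifold $\Sigma$, the adjoint of the linearized constraint map is overdetermined elliptic, so the range of that map is the orthogonal complement of a finite-dimensional space. The elements of this space satisfy linear ordinary differential equations along geodesics, and vanish identically if they vanish on an open set; see \cite{CS}. We can therefore extend the right side from $X$ to an element of the range.

Choose the time derivatives of lapse and shift so that $\Upsilon'u=0$ at $t=0$. Solve $U_t=A_0U+\tilde F$, where $\tilde F$ is the forcing that corresponds to an extension of $F$. The argument of Lemma \ref{prop} gives $\Upsilon'u=0$ and $E_0'(\Phi_0)u=F$ on $X$.

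By Corollary \ref{fred}, the Laplace transform $\hat U(z)=(z-A_0)^{-1}(U(0)+\tilde F/z)$ is meromorphic in $\Rep z>-1$. The gauge condition is a time-independent linear condition on Cauchy data, so it holds for $\hat U(z)$. Hence the residue of $e^{zt}\hat U(z)$ at $z=0$ gives a solution $u$ of $E_0'(\Phi_0)u=F$ that is polynomial in $t$.

Proposition \ref{uems} yields $\partial_tu=\mL_Y\Phi_0+\Phi_0'\dot b$. With $Y_1=\int_0^tY$, the field
$$u_1=u-\mL_{Y_1}\Phi_0-t\Phi_0'\dot b$$
is stationary, and $F=E_0'(\Phi_0)(u_1+t\Phi_0'\dot b)$. By \eqref{charge} the fluxes of $F$ are the charges of $\Phi_0'\dot b$. Thus $\dot b=0$.
\end{proof}

\begin{lemma}\label{Z}
Let $g$ be smooth and stationary, and $(\alpha,g)$ close to $(0,g_0)$. For all large $s$, smooth stationary one-forms $Z$ satisfy
$$\|Z\|_{H^{s+1}(X)}\le C\big(\|\nabla_\mu(JZ)^{\mu\nu}\|_{H^s(X)}+\|Z\|_{L^2(X)}\big).$$
The constant depends on $s$ and on bounds for finitely many derivatives of $g$.
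\end{lemma}

\begin{proof}
The operator is a principally scalar wave operator for $\hat g$. Its first-order form has a smooth symmetrizer, and the proofs of \eqref{ea} and \eqref{cut}, which do not use \eqref{par}, apply to it. Let $U$ be the Cauchy data of $Z$, multiplied by an outflow cut-off that equals $1$ near $\operatorname{supp}\psi_1$. The two estimates together give
$$\|\psi U\|_s\le C\big(\|\psi_1AU\|_s+\|U\|_{s-1/2}\big).$$
This controls $Z$ outside the collars. Near the collars $|V|>1$, so the stationary equation is hyperbolic with $x$ as time variable. Its energy estimate extends the bound to $\partial X$. Interpolation finishes the proof.
\end{proof}

\begin{lemma}\label{flux}
If $\Phi$ is stationary and invariant under $K$, where $K$ is $\partial_t$ or a rotation, then the flux of $E_\alpha(\Phi)^{\mu\nu}K_\nu$ with respect to $g$ vanishes.
\end{lemma}

\begin{proof}
By \eqref{bianchi} the flux does not depend on $x$. Let $\chi_0(x)$ equal $0$ near $x_-$ and $1$ near $x_+$. The flow of $\chi_0K$ preserves $(\R/\mathbb Z)\times X$, and hence the action \eqref{action} on this manifold. The variation $\mL_{\chi_0K}\Phi$ vanishes near the boundary. Therefore
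$$0=\int E_\alpha(\Phi)\cdot\mL_{\chi_0K}\Phi\,d\mathrm{vol}_g=2\int\chi_0'\,E^{\mu\nu}K_\nu\,\partial_\mu x\,d\mathrm{vol}_g ,$$
and the last integral is the flux.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $U_t=\mN(\alpha,U,\theta,F)$ be the first-order form, with absorption, of
$$P_\alpha(\Phi_0+u,\theta)=E_0(\Phi_0)+F\quad\text{on }\R\times\Sigma .$$
Suppose that time-independent $U,\theta,F,\Psi$ satisfy
\begin{equation}\label{stat}
\mN(\alpha,U,\theta,F)+\Psi=0,\qquad\Psi=0\text{ on }X .
\end{equation}
Then $\Phi=\Phi_0+u$ is stationary, and on $X$
\begin{equation}\label{res}
E_\alpha(\Phi)=F-JZ,\qquad Z=\Upsilon(\Phi)-\theta .
\end{equation}
For $\alpha=0$, the extended Kerr--de Sitter metrics give a smooth equivariant family $(U_b,\theta_b,0,\Psi_b)$ of solutions with $Z=0$. It vanishes at $b_0$. The linearization of \eqref{stat} at this point is
$$\mathcal D(U,\theta,F,\Psi)=A_0U+\big(0,r\mP(dt)^{-1}(J\theta+F)\big)+\Psi .$$

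\emph{Step 1: a linear isomorphism.} The range of $A_0$ has finite codimension, and on $X$ the first component of $A_0(0,U_2)$ is $U_2$. Hence $\mathcal D$ maps onto $C^\infty$ when $(F,\Psi)$ ranges over a suitable finite-dimensional, rotation-invariant space. Let $\mathcal F$ be the space of its components $F$, and put
$$\mO=\{(Z,F)\in C^\infty(X)\times\mathcal F:\ F-JZ\text{ is admissible}\},$$
with $J$ taken at $(0,g_0)$. By Lemma \ref{Z}, $\mO$ is finite-dimensional. Let $\ell$ be the $L^2$-orthogonal projection onto $\mO$.

For $(Z,F)\in\mO$, Lemma \ref{exact} gives a stationary $u$ with $E_0'(\Phi_0)u=F-JZ$. Set $\theta=\Upsilon'u-Z$ and extend $u$ and $\theta$ to $\Sigma$. Then $\mathcal D(U,\theta,F,\Psi)=0$ for some $\Psi$ that vanishes on $X$. By averaging, these choices can be made linear and equivariant. So there is a finite-dimensional invariant space $\mathcal Y$ of triples $(\theta,F,\Psi)$, with $F\in\mathcal F$, such that
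$$C^\infty\times\mathcal Y\to C^\infty\times\mO,\qquad(U,\theta,F,\Psi)\mapsto\big(\mathcal D(U,\theta,F,\Psi),\ \ell(\Upsilon'u-\theta,F)\big)$$
is onto. Its kernel is finite-dimensional. Appending the orthogonal projection $\ell_1$ onto this kernel makes the map bijective.

\emph{Step 2: the nonlinear problem.} We seek $(U,\theta,F,\Psi)=(U_b,\theta_b,0,\Psi_b)+W$ with $W\in C^\infty\times\mathcal Y$, subject to \eqref{stat} and
\begin{equation}\label{side}
\ell(\Upsilon(\Phi)-\theta,F)=0,\qquad\ell_1W=0 .
\end{equation}
This is a smooth tame system. Its linearization at any nearby point is a $\delta_0$-close operator, bordered by finitely many unknowns and conditions. By Corollary \ref{fred} and Step 1 it has index zero.

By \eqref{tame} and Rellich's theorem, the linearizations are uniformly bounded below in $\mH^{s_0}$ on a neighbourhood of the base point. Otherwise a weak limit would be a nonzero element of the kernel in Step 1. They are thus invertible on $C^\infty$. By \eqref{tame} for all $s$, the inverses form a tame continuous family.

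The Nash--Moser theorem \cite[Theorems II.3.1.1 and III.1.1.1]{Ha} now gives a locally unique solution $W(p)$, smooth in $p$. By uniqueness it vanishes for $\alpha=0$ and is equivariant. In particular it is invariant under the rotations that fix $a$.

\emph{Step 3: the error vanishes.} Suppose that $(Z,F)\ne0$ along a sequence $p\to p_0$, and divide these pairs by their $L^2$ norms. By \eqref{bianchi} and \eqref{res},
$$2\nabla_\mu(JZ)^{\mu\nu}=2\nabla_\mu F^{\mu\nu}-F_\phi\nabla^\nu\phi .$$
Since $\mathcal F$ is finite-dimensional, Lemma \ref{Z} shows that a subsequence converges in $C^\infty$ to some $(Z_*,F_*)\ne0$. We may assume that the symmetry axes converge as well.

The field $F_*-JZ_*$ is divergence-free and axisymmetric. By Lemma \ref{flux} its fluxes for $\partial_t$ and for the axial rotation vanish. The other two vanish by axisymmetry. Hence $(Z_*,F_*)\in\mO$, while \eqref{side} gives $\ell(Z_*,F_*)=0$. This is a contradiction. So $Z=0$ and $F=0$ near $p_0$, and $\Phi_{\alpha,b}:=\Phi$ solves \eqref{EL} on $\R\times X$.

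Finally, differentiate the scalar equation with respect to $\alpha$ at $p_0$:
$$2\big(\Box_{g_0}-\mathcal W''(0)\big)\partial_\alpha\phi=-f'(0)\Big(\frac{48m_0^2}{r^6}+\frac{8\Lambda^2}3\Big).$$
Thus $\partial_\alpha\phi$ is not constant. Since $\phi=0$ for $\alpha=0$, the scalar field is not constant for $p$ near $p_0$ with $\alpha\neq0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AD} L.~F. Abbott and S.~Deser. Stability of gravity with a cosmological constant. {\em Nuclear Phys. B}, 195:76--96, 1982.

\bibitem{BKKK} J.~L. Bl\'azquez-Salcedo, F.~S. Khoo, B.~Kleihaus, and J.~Kunz. Black holes in alternative theories of gravity. arXiv:2609.03983, 2026.

\bibitem{BSYG} A.~Bryant, H.~O. Silva, K.~Yagi, and K.~Glampedakis. Eikonal quasinormal modes of black holes beyond general relativity III: scalar Gauss--Bonnet gravity. {\em Phys. Rev. D}, 104:044051, 2021.

\bibitem{CS} J.~Corvino and R.~M. Schoen. On the asymptotics for the vacuum Einstein constraint equations. {\em J. Differential Geom.}, 73:185--217, 2006.

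\bibitem{DR} M.~Dafermos and I.~Rodnianski. The red-shift effect and radiation decay on black hole spacetimes. {\em Comm. Pure Appl. Math.}, 62:859--919, 2009.

\bibitem{Dy} S.~Dyatlov. Spectral gaps for normally hyperbolic trapping. {\em Ann. Inst. Fourier}, 66:55--82, 2016.

\bibitem{ER} W.~E. East and J.~L. Ripley. Evolution of Einstein-scalar-Gauss-Bonnet gravity using a modified harmonic formulation. {\em Phys. Rev. D}, 103:044040, 2021.

\bibitem{Fa} A.~J. Fang. Nonlinear stability of the slowly-rotating Kerr--de Sitter family. arXiv:2112.07183.

\bibitem{Ha} R.~S. Hamilton. The inverse function theorem of Nash and Moser. {\em Bull. Amer. Math. Soc.}, 7:65--222, 1982.

\bibitem{H17} P.~Hintz. Resonance expansions for tensor-valued waves on asymptotically Kerr--de Sitter spaces. {\em J. Spectr. Theory}, 7:519--557, 2017.

\bibitem{H18} P.~Hintz. Non-linear stability of the Kerr--Newman--de Sitter family of charged black holes. {\em Ann. PDE}, 4:11, 2018.

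\bibitem{H26} P.~Hintz. Nonlinear stability of subextremal Kerr black holes. arXiv:2606.28253, 2026.

\bibitem{HPV} P.~Hintz, O.~Petersen, and A.~Vasy. Conditional non-linear stability of Kerr--de Sitter spacetimes in the full subextremal range. arXiv:2508.06620, 2025.

\bibitem{HV} P.~Hintz and A.~Vasy. The global non-linear stability of the Kerr--de Sitter family of black holes. {\em Acta Math.}, 220:1--206, 2018.

\bibitem{HPS} M.~W. Hirsch, C.~C. Pugh, and M.~Shub. {\em Invariant Manifolds}, volume 583 of {\em Lecture Notes in Math.} Springer, Berlin, 1977.

\bibitem{Ka} P.~Kanti, N.~E. Mavromatos, J.~Rizos, K.~Tamvakis, and E.~Winstanley. Dilatonic black holes in higher curvature string gravity. {\em Phys. Rev. D}, 54:5049--5058, 1996.

\bibitem{KR} \'A.~D. Kov\'acs and H.~S. Reall. Well-posed formulation of Lovelock and Horndeski theories. {\em Phys. Rev. D}, 101:124003, 2020.

\bibitem{Me} G.~M\'etivier. {\em Para-differential Calculus and Applications to the Cauchy Problem for Nonlinear Systems}. Edizioni della Normale, Pisa, 2008.

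\bibitem{NZ} S.~Nonnenmacher and M.~Zworski. Decay of correlations for normally hyperbolic trapping. {\em Invent. Math.}, 200:345--438, 2015.

\bibitem{PR} G.~Papallo and H.~S. Reall. On the local well-posedness of Lovelock and Horndeski theories. {\em Phys. Rev. D}, 96:044019, 2017.

\bibitem{Sr} M.~Sroczinski. Global existence and decay of small solutions for quasi-linear second-order uniformly dissipative hyperbolic-hyperbolic systems. arXiv preprint, 2023.

\bibitem{Sz} J.~Szeftel. Kerr stability in the full subextremal range. arXiv:2609.40068, 2026.

\bibitem{Ta} M.~E. Taylor. {\em Pseudodifferential Operators and Nonlinear PDE}. Birkh\"auser, Boston, 1991.

\bibitem{Va} A.~Vasy. Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces (with an appendix by S.~Dyatlov). {\em Invent. Math.}, 194:381--513, 2013.

\bibitem{We} S.~Weinberg. Effective field theory for inflation. {\em Phys. Rev. D}, 77:123541, 2008.

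\bibitem{WZ} J.~Wunsch and M.~Zworski. Resolvent estimates for normally hyperbolic trapped sets. {\em Ann. Henri Poincar\'e}, 12:1349--1385, 2011.

\end{thebibliography}

\end{document}
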